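\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[compact]{titlesec}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\imb}{imb}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\down}{down}
\DeclareMathOperator{\price}{price}

\title{Dispatching $k$ Taxis with Polynomial Competitive Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
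In the online $k$-taxi problem, each request is a pair of points in a metric
space. One of $k$ taxis must drive to the first point and carry a passenger to
the second, and the cost is the distance driven without a passenger. Coester,
Huang and Poon (2026) obtained the competitive ratio $9^{k-1}$ on general
metrics. We show that against an oblivious adversary the ratio $O(k^5\log k)$ is
achievable on every metric space. On metrics with $n$ points we achieve
$O(\log^2 n)$, which is optimal.
\end{abstract}

\section{Introduction}

In the (hard) \emph{$k$-taxi problem}, $k$ taxis start at given points of a
metric space $(V,d)$. At time $t=1,\dots,T$ a request $(p_t,q_t)\in V\times V$
arrives. Before seeing the next request, we must bring a taxi to $p_t$, and that
taxi is then relocated to $q_t$ for free. Our cost $ALG$ is the total distance
that the taxis drive empty. A randomized algorithm is
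\emph{$\rho$-competitive} if
\[ \E[ALG]\le \rho\cdot OPT \]
for every request sequence fixed in advance, where $OPT$ is the optimal offline
cost. Thus the adversary is oblivious, and we allow no additive constant. The
case $p_t=q_t$ is the $k$-server problem.

The problem was proposed by Karloff and introduced by Fiat, Rabani and
Ravid~\cite{FRR90}. Coester and Koutsoupias~\cite{CK19} showed that it is much
harder than the $k$-server problem: deterministic algorithms, and randomized
ones facing an adaptive adversary, have ratio at least $2^k-1$. They also gave a
randomized algorithm with this ratio on hierarchically separated trees (HSTs).
On general metrics, finite ratios were known only for $k\le 3$
(see~\cite{CP25}) until Coester, Huang and Poon~\cite{CHP26} obtained
$9^{k-1}$. The exponential lower bound does not apply to oblivious adversaries.
Even so, we know of no earlier subexponential bound in terms of $k$ alone, on
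general metrics or on HSTs. Our main result is a polynomial bound.

\begin{theorem}\label{thm:main}
On every metric space, the $k$-taxi problem has an $O(k^5\log k)$-competitive
randomized algorithm.
\end{theorem}

A second line of work lets the ratio depend on the number of points $n$ and the
aspect ratio $\Delta$. The known bounds are $O(2^k\log n)$~\cite{CK19},
$O(n^2\log^2k\log n)$~\cite{BBCS21},
$2^{O(\sqrt{\log k\log\Delta})}\log_\Delta n$~\cite{BCN23}, and
$O(\log^3\Delta\,\log^2(nk\Delta))$, the last due to Gupta, Kumar and
Panigrahi~\cite{GKP24}. Bubeck, Coester and Rabani~\cite{BCR23} constructed
$n$-point metrics on which the ratio is $\Omega(\log^2 n)$ for $k=n-1$, and
pointed out that no matching upper bound was known for taxis. We give one.

\begin{theorem}\label{thm:finite}
On every metric space with $n$ points, and for every $k$, the $k$-taxi problem
has an $O(\log^2 n)$-competitive randomized algorithm.
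\end{theorem}

Both algorithms rest on the idea with which Argue, Gupta, Guruganesh and
Tang~\cite{AGGT} and, independently, Sellke~\cite{Sel20} chase convex bodies:
follow a \emph{Steiner point of the work function}. (Steiner points were first
used for nested bodies in~\cite{BKLLS20}.) This idea suits taxis because a free
ride translates the vector of taxi counts, and the Steiner point commutes with
translations. Section~\ref{sec:finite} uses it to give a short proof of
Theorem~\ref{thm:finite}, and can be read on its own.

Theorem~\ref{thm:main} takes two steps. Section~\ref{sec:stands} applies the
Steiner point when the taxis are confined to a small set of points that changes
over time. Section~\ref{sec:reduction} shows how to choose such a set online,
with $O(k)$ points, while increasing the offline cost by a factor of $O(k^2)$.
Coester and Huang~\cite{CH26} suggested finding such a set as a route to a
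finite ratio, and we use their embedding theorem.

Finally, Section{~}\ref{sec:lower} deduces a lower bound of $\Omega(k^2)$
from~\cite{BCR23}. The randomized competitive ratio is therefore
$k^{\Theta(1)}$, in contrast with the bound $O(\log^2k)$ recently announced for
$k$ servers~\cite{OAI26}. We do not determine the exponent, and we make no claim
about running time in Theorem~\ref{thm:main}.

\subsection{Notation}
\label{sec:notation}

We assume $k,n\ge2$. Each initial taxi creates a \emph{slot} at its position.
Request $t$ creates a \emph{pick-up} $s_t$ at $p_t$, and then a slot at $q_t$.
Slots and pick-ups are called \emph{tokens}; the distance between two tokens is
the distance between their locations. A \emph{schedule} for $t$ requests matches
each of $s_1,\dots,s_t$ to a distinct slot created before it. It leaves $k$
slots \emph{idle}, and these are the positions of the taxis. For a set of edges
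$S$ we write $d(S)$ for its total length. By the triangle inequality, $OPT$ is
the least length of a schedule for all the requests.

The \emph{work function} $w_t(C)$ is the least cost of serving $t$ requests and
ending in the configuration $C$. We use its Steiner point in the conjugate form
of~\cite{Sel20}: add a random linear function of $C$ with coefficient vector
$X$, and average the minimizer over $X$. If $W_t(X)$ is the minimum value, then
this average can be read off from $\E[\nabla W_t(X)]$. When $W_t$ is
nondecreasing in $t$, integration by parts bounds the movement of the average by
a telescoping sum.

We need two embedding theorems. Both produce HST metrics, of which we use only
that they are ultrametrics.

\begin{theorem}[Fakcharoenphol, Rao and Talwar~\cite{FRT04}]\label{thm:frt}
For every $n$-point metric $d$ there is a random ultrametric $U\ge d$ with
$\E[U(x,y)]\le O(\log n)\,d(x,y)$ for all $x,y$.
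\end{theorem}

\begin{theorem}[Coester and Huang~\cite{CH26}]\label{thm:ch}
Let points of a metric space arrive and depart in an order fixed in advance,
with at most $N$ present at any time. There is a randomized online algorithm
that, after each update $t$, outputs an ultrametric $U_t$ on the present points
such that $U_t\ge d$, $U_t\le U_{t-1}$ on pairs present at both times, and
$\E[U_t(x,y)]\le O(N\log N)\,d(x,y)$ for all present $x,y$.
\end{theorem}

\section{The Algorithm for Finite Metrics}
\label{sec:finite}

The algorithm perturbs the distances once, and from then on keeps its taxis at
the idle slots of an optimal schedule. It can be viewed as the Permutation
algorithm for online matching~\cite{KP93,KMV94}, perturbed in the manner of
Kalai and Vempala~\cite{KV05}. The perturbation is defined on a shallow tree,
which we get by the depth reduction of Bansal, Buchbinder, M\k{a}dry and
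Naor~\cite{BBMN15}.

\begin{lemma}\label{lem:tree}
There is a random rooted tree with leaf set $V$ whose metric $D$ satisfies
$D\ge d$ and $\E[D(x,y)]\le O(\log n)\,d(x,y)$. Each node has at most half as
many leaves as its parent, and each edge is at most half as long as the edge
above it.
\end{lemma}

\begin{proof}
Take $U$ from Theorem~\ref{thm:frt} and round its distances up to powers of two.
The nodes will be balls of $U$, and the root is $V$. The children of a node $A$
with $|A|\ge2$ are the maximal balls $B\subset A$ with $|B|\le|A|/2$. Let $B^+$
be the smallest ball strictly containing $B$, and give the edge above $B$ the
length $\ell_B:=\operatorname{diam}(B^+)$. Edges below $B$ have length at most
$\operatorname{diam}(B)\le\ell_B/2$. If $B,B'$ are distinct children of $A$,
then $B^+$ and $B'^+$ each contain more than half of $A$, so they are nested.
Hence $U(x,y)=\max(\ell_B,\ell_{B'})$ for $x\in B$ and $y\in B'$, which gives
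$U\le D\le 4U$.
\end{proof}

Fix this tree, and let $OPT_D$ be the optimal cost in the metric $D$. Number the
children of each node $1,2,\dots$ in decreasing order of size. For a leaf $x$,
let $j_i(x)$ be the number of its ancestor at depth $i\ge1$, and let $\ell_i(x)$
be the length of the edge above that ancestor. Child number $j$ has at most a
$1/j$ fraction of its parent's leaves, so $\prod_ij_i(x)\le n$. Since the depth
is at most $\log_2n$, the numbers $\lambda_j:=6\ln(j+1)$ satisfy
\begin{equation}\label{eq:code}
\sum_i\lambda_{j_i(x)}\le 12\ln n .
\end{equation}
Let $\phi(x)$ be the vector, indexed by pairs $(i,j)$ with $i\le\log_2n$ and
$j\le n$, that has the entry $\ell_i(x)$ in each position $(i,j_i(x))$ and is
zero elsewhere. Different nodes of the same depth and number share a coordinate.
This sharing is what keeps the boundary terms small when we integrate by parts.

For a vector $X$ with entries in $[0,\frac12]$, the \emph{price} of matching the
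slot $a$ to the pick-up $s$ is
\[ D(a,s)+\langle X,\phi(s)-\phi(a)\rangle . \]
It lies between $\frac12D(a,s)$ and $\frac32D(a,s)$, because
$\|\phi(s)-\phi(a)\|_1\le D(a,s)$. Let $W_t(X)$ be the least price of a schedule
for $t$ requests. The total perturbation of a schedule depends only on its idle
slots, so $W_t$ is the conjugate of the work function up to a linear term. The
increments $\delta_t:=W_t-W_{t-1}$ satisfy, for every $X$,
\begin{equation}\label{eq:telescope}
\delta_t(X)\ge0\qquad\text{and}\qquad
\sum_t\delta_t(X)=W_T(X)\le\tfrac32\,OPT_D .
\end{equation}

\begin{algorithm}
\caption{Taxis on a Finite Metric}\label{alg:finite}
\begin{algorithmic}[1]
\State Draw independent $X_{ij}\in[0,\frac12]$, with density $f_j(x)$
  proportional to $e^{-\lambda_jx}$
\State $S_0\gets\varnothing$
\For{$t=1,2,\dots$}
  \State $S_t\gets$ a schedule of price $W_t(X)$ that uses the slots of
    $S_{t-1}$ and one more slot $a_t$\label{ln:augment}
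  \State Serve request $t$ with the taxi at $a_t$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:exchange}
The schedule in line~\ref{ln:augment} exists.
\end{lemma}

\begin{proof}
Let $S$ be any cheapest schedule for $t$ requests. In the symmetric difference
$S_{t-1}\sd S$, the pick-up $s_t$ has degree one and all other pick-ups have
even degree. So the component $P$ of $s_t$ is a path, ending at a slot that is
idle in $S_{t-1}$. Now $S_{t-1}\sd P$ and $S\sd P$ are schedules for $t$ and
$t-1$ requests. Their prices add up to $W_t(X)+W_{t-1}(X)$, so both are
cheapest.
\end{proof}

Each request thus takes one shortest augmenting path computation. The tree path
from $a_t$ to $s_t$ first goes up and then goes down; let $\up_t$ and $\down_t$
be the lengths of the two parts.

\begin{lemma}\label{lem:gradient}
For almost every $X$, we have
$\down_t-\frac12\up_t\le\sum_i\partial_{i,j_i(s_t)}\,\delta_t(X)$.
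\end{lemma}

\begin{proof}
Each $W_t$ is a minimum of finitely many affine functions. So for almost every
$X$, its gradient is the gradient of the price of any cheapest schedule, and
hence $\nabla\delta_t(X)=\phi(s_t)-\phi(a_t)$. The claim is trivial if $a_t$ and
$s_t$ are at the same leaf. Otherwise, let $i_0$ be the first depth at which
their ancestors differ. The terms with $i<i_0$ vanish, and
$j_{i_0}(a_t)\neq j_{i_0}(s_t)$. The sum is therefore at least
\[ \sum_{i\ge i_0}\ell_i(s_t)-\sum_{i>i_0}\ell_i(a_t)
   \ \ge\ \down_t-\tfrac12\up_t . \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Integrate by parts in the coordinate $X_{ij}$. Since $f_j'=-\lambda_jf_j$ and
$\delta_t\ge0$,
\[ \E[\partial_{ij}\delta_t]\le\lambda_j\,\E[\delta_t]
   +f_j(\tfrac12)\,\E[\delta_t\mid X_{ij}=\tfrac12],
   \qquad\text{where } f_j(\tfrac12)=\frac{6\ln(j+1)}{(j+1)^3-1}. \]
Insert this into Lemma~\ref{lem:gradient}. Bound the first terms
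using~\eqref{eq:code}, and extend the sum of the boundary terms to all pairs
$(i,j)$. Summing over $t$ with~\eqref{eq:telescope} gives
\[ \E\sum_t\big(\down_t-\tfrac12\up_t\big)
   \le\Big(12\ln n+\log_2n\cdot\sum_{j\ge1}f_j(\tfrac12)\Big)\cdot\tfrac32\,OPT_D
   =O(\log n)\cdot OPT_D . \]
Next, let $h(x)$ be the distance from the root to $x$. Then
\[ \sum_t(\up_t-\down_t)=\sum_t\big(h(a_t)-h(s_t)\big)
   =\sum_{(a,s)\in S_T}\big(h(a)-h(s)\big)\le D(S_T)\le2W_T(X)\le3\,OPT_D . \]
As $\up_t+\down_t=4(\down_t-\frac12\up_t)+3(\up_t-\down_t)$, the expected cost
in the tree is $O(\log n)\cdot OPT_D$. By Lemma~\ref{lem:tree}, the true cost is
no larger, and $\E[OPT_D]\le O(\log n)\cdot OPT$.
\end{proof}

\section{The Algorithm for Few Stands}
\label{sec:stands}

In an \emph{instance with $N$ stands}, the taxis may only occupy a nonempty set
of at most $N$ \emph{open stands}, which are points of $V$. Initially these are
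the taxi positions. The input is a sequence of \emph{steps}. Each step opens a
stand, closes a stand, or requests a ride between open stands. Before each step
we may move taxis among the open stands, paying the distance. This move must
empty a stand that is about to close, and must put a taxi at the start of a
requested ride.

\begin{proposition}\label{prop:stands}
There is an $O(N^3\log N)$-competitive randomized algorithm for instances with
$N$ stands.
\end{proposition}

The plan is (a)~to embed the stands into a changing tree, (b)~to follow a
Steiner point in $2N$ dimensions, and (c)~to round the resulting fractional
solution. When the tree changes, the perturbation must change too. We keep $W_t$
nondecreasing by raising the prices of past moves. Edge weights that vary slowly
with depth play a similar role in~\cite{BCR22}.

\subsection{The Changing Tree}

Apply Theorem~\ref{thm:ch} to the open stands and fix its random choices. Let
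$U_t$ be the ultrametric after step $t$. For $i\in\Z$, a \emph{cell} of level
$i$ is a class of the equivalence relation $U_t(x,y)\le2^i$. Such a cell $e$ has
\emph{length} $\ell_e:=2^i$, and its \emph{parent} is the cell of level $i+1$
containing it. Cells of different levels are regarded as distinct. They form a
tree $\cT_t$. For a vector $y$ on the stands whose entries sum to zero, put
$y(e):=\sum_{x\in e}y(x)$ and
\[ \|y\|_t:=\sum_{e\in\cT_t}\ell_e\,|y(e)| . \]
This is the transportation cost in $\cT_t$. If $i$ is the highest level that
separates two stands, their tree distance is $2^{i+2}$, which lies between $U_t$
and $4U_t$. Let $OPT_\cT$ be the optimal cost when the move before step $t$ is
measured in $\cT_{t-1}$.

Distances never increase. So the stands of a cell of $\cT_{t-1}$ that remain
open lie in a single cell of $\cT_t$ of the same level, its \emph{successor}. A
cell whose only stand closes has no successor.

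We give the open stands distinct \emph{ranks} in $\{1,\dots,N\}$. The rank of a
cell is the least rank of its stands. A new stand takes any unused rank. When a
stand $x$ closes, we choose another stand $x'$ in the lowest cell that contains
$x$ and some other stand, and give $x'$ the smaller of their two ranks. Every
cell that contains $x$ and has a successor also contains $x'$. Hence the rank of
a successor never exceeds the rank of the original cell.

A cell is a \emph{top} cell if its parent has smaller rank. The \emph{grade} of
a cell of rank $r$ is $2r-1$ if it is a top cell, and $2r$ otherwise. Grades
also never increase on passing to a successor: if the rank stays the same, then
a top cell stays a top cell. Let $\Gamma_t(y)\in\R^{2N}$ be the vector whose
$g$-th entry is the sum of $\ell_e\,y(e)$ over the cells $e\in\cT_t$ of grade
$g$.

\begin{lemma}\label{lem:norm}
If the entries of $y$ sum to zero, then $\|y\|_t\le4\,\|\Gamma_t(y)\|_{\ell_1}$.
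\end{lemma}

\begin{proof}
For each stand $x$ other than the one of least rank, exactly one top cell $e_x$
has the rank of $x$. Join $x$ to the stand of least rank in the parent of $e_x$;
their tree distance is $4\ell_{e_x}$. These links form a rooted spanning tree of
the stands, in which the subtree of $x$ is exactly the set $e_x$. Routing $y$
along the links costs $4\sum_x\ell_{e_x}|y(e_x)|$. The numbers
$\ell_{e_x}y(e_x)$ are distinct odd-indexed entries of $\Gamma_t(y)$.
\end{proof}

\subsection{Following the Steiner Point}

A configuration is a vector of taxi counts. Consider a solution $\sigma$ for
some initial steps, and let $y_\tau$ be the change in its configuration caused
by the move before step $\tau$. A \emph{crossing} is a pair $(\tau,e)$ with
$e\in\cT_{\tau-1}$. At time $t\ge\tau-1$, the crossing \emph{belongs} to the
cell reached from $e$ by taking successors, until we arrive in $\cT_t$ or at a
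cell with no successor. Let $g_t(\tau,e)$ be the grade of that cell.

Set $\eta:=1/(6N)$ and $c_g:=2-g/(2N)$. For $X\in[-\eta,\eta]^{2N}$, define
\[ \price_t(\sigma,X):=\sum_{(\tau,e)}\ell_e
   \Big(c_{g_t(\tau,e)}\,|y_\tau(e)|+X_{g_t(\tau,e)}\,y_\tau(e)\Big). \]
Each unit of movement has a price in $[0,3]$. When the grade of a crossing
drops, its unit price rises by at least $1/(2N)-2\eta=\eta$. Let $W_t(X)$ be the
minimum of $\price_t(\sigma,X)$ over the finitely many solutions for $t$ steps.
Let $\sigma_t(X)$ be a minimizer, with ties broken in a fixed order, and let
$C_t(X)$ be its configuration after the last move and before step $t$ is carried
out. Our fractional position at that moment is the Steiner point
\[ z_t:=\E[C_t(X)],\qquad X\text{ uniform in }[-\eta,\eta]^{2N}. \]
It is an average of feasible configurations. So it is zero at a stand about to
close, and at least one at the start of a ride. Let $z_t^+$ be the result of
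carrying out step $t$ on $z_t$, and let $z_0^+$ be the initial configuration.
Let $L_t$ be the set of cells of $\cT_{t-1}$ whose successor has a smaller
grade.

\begin{lemma}\label{lem:fractional}
We have
\[ \sum_t\|z_t-z_{t-1}^+\|_{t-1}\le O(N^2)\,OPT_\cT
   \quad\text{and}\quad
   \sum_t\sum_{e\in L_t}\ell_e\dist(z_t(e),\Z)\le18N\,OPT_\cT . \]
\end{lemma}

\begin{proof}
Let $J_t(X)$ be the sum of $\ell_e|y_\tau(e)|$, for the solution $\sigma_t(X)$,
over the crossings whose grade drops at step $t$. Discarding the last move of
$\sigma_t$ leaves a solution for $t-1$ steps. Hence
\[ W_t\ \ge\ \price_{t-1}(\sigma_t,X)+\eta J_t\ \ge\ W_{t-1}+\eta J_t . \]
Thus $\delta_t:=W_t-W_{t-1}$ is nonnegative. For every $X$ we have
$\sum_t\delta_t\le3\,OPT_\cT$, and so $\sum_tJ_t\le18N\,OPT_\cT$. Integrating in
the coordinate $X_g$,
\[ \big|\E[\partial_g\delta_t]\big|\le\frac1{2\eta}
   \Big(\E[\delta_t\mid X_g=\eta]+\E[\delta_t\mid X_g=-\eta]\Big). \]
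Summing over $t$ and $g$ gives
\begin{equation}\label{eq:steiner}
\sum_t\big\|\E[\nabla\delta_t]\big\|_{\ell_1}\le36N^2\,OPT_\cT .
\end{equation}

We now relate this gradient to the movement. The number of taxis in a cell
changes only through moves, rides and mergers of cells. So for a cell
$e'\in\cT_{t-1}$, the sum of $y_\tau(e)$ over the crossings that belong to $e'$
at time $t-1$ equals the current number of taxis in $e'$ minus an integer
$b_{e'}$. This integer accounts for the initial taxis and the rides, and does
not depend on the solution. For an earlier cell with no successor, the sum
itself does not depend on the solution, because the cell ended empty.

Let $G_t(\sigma)$ be the gradient of $\price_t(\sigma,\cdot)$. By the previous
paragraph,
\[ \E\big[G_{t-1}(\sigma_t)-G_{t-1}(\sigma_{t-1})\big]
   =\Gamma_{t-1}(z_t-z_{t-1}^+). \]
Also, $\nabla\delta_t=G_t(\sigma_t)-G_{t-1}(\sigma_{t-1})$ almost everywhere,
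and $\|G_t(\sigma_t)-G_{t-1}(\sigma_t)\|_{\ell_1}\le2J_t$. Lemma~\ref{lem:norm}
gives
\[ \|z_t-z_{t-1}^+\|_{t-1}\le4\,\|\E[\nabla\delta_t]\|_{\ell_1}+8\,\E[J_t], \]
and the first claim follows from~\eqref{eq:steiner}. For the second, the
triangle inequality gives $J_t\ge\sum_{e\in L_t}\ell_e|C_t(e)-b_e|$, and
$\E|C_t(e)-b_e|\ge\dist(z_t(e),\Z)$.
\end{proof}

\subsection{Rounding}

We adapt the balanced rounding of~\cite{BBMN15}. For an integer random variable
$\xi$ with mean $\bar\xi$, let $\imb(\xi)$ be the expected distance from $\xi$
to the interval $[\lfloor\bar\xi\rfloor,\lceil\bar\xi\rceil]$. If a random
variable $\zeta$ takes values in $\{m,m+1\}$ for some integer $m$, then
\begin{equation}\label{eq:imb}
\imb(\xi)\le2\,\E|\xi-\zeta| .
\end{equation}
This is clear if $m<\bar\xi<m+1$. If $\bar\xi\ge m+1$, then
$\imb(\xi)\le\E|\xi-\bar\xi|=2\,\E(\xi-\bar\xi)_+\le2\,\E|\xi-\zeta|$, and the
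case $\bar\xi\le m$ is symmetric. The \emph{imbalance} of a random configuration
$C$ in a tree is $I(C):=\sum_e\ell_e\imb(C(e))$. We call $C$ \emph{balanced} if
$I(C)=0$.

\begin{lemma}\label{lem:balance}
A random configuration $C$ can be moved to a balanced one with the same mean, at
expected tree cost at most $9I(C)$.
\end{lemma}

\begin{proof}
Let $z:=\E[C]$. Among all couplings of $C$ with a random configuration $C'$ of
mean $z$, choose one that minimizes $\E\|C'-C\|+9I(C')$. It exists by
compactness, and its value is at most $9I(C)$. It suffices to show that $C'$ is
balanced.

Suppose not, and let $e$ be a highest cell with $\imb(C'(e))>0$. There are
configurations $A,B$ in the support of $C'$ with $A(e)>z(e)>B(e)$, such that one
of these two counts lies outside $[\lfloor z(e)\rfloor,\lceil z(e)\rceil]$. In
particular $A(e)\ge B(e)+2$. The counts in the parent of $e$ differ by at most
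one, so $A(e')<B(e')$ for some sibling $e'$ of $e$. Descending from $e$, we find
a stand $x$ such that $A$ exceeds $B$ on every cell from $e$ down to $x$.
Likewise there is a stand $x'$ such that $B$ exceeds $A$ on every cell from $e'$
down to $x'$.

On a small probability mass $\varepsilon$ of $A$, move a taxi from $x$ to $x'$.
On the same mass of $B$, move a taxi from $x'$ to $x$. This preserves the mean
and costs $8\varepsilon\ell_e$. In each affected cell, the larger count drops by
one and the smaller rises by one, so by convexity no term of $I(C')$ increases.
The term of $e$ drops by at least $\varepsilon\ell_e$. This contradicts
minimality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stands}]
After step $t-1$, we hold a random configuration of mean $z_{t-1}^+$ that is
balanced in $\cT_{t-1}$. Move each taxi at random according to an optimal
transportation plan from $z_{t-1}^+$ to $z_t$. The expected cost is
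$\|z_t-z_{t-1}^+\|_{t-1}$, and by~\eqref{eq:imb} the imbalance is at most twice
this. Rebalance using Lemma~\ref{lem:balance}. Single stands are cells at low
levels, so the count at each stand $x$ is now $\lfloor z_t(x)\rfloor$ or
$\lceil z_t(x)\rceil$. Hence step $t$ can be carried out with probability one.

A ride shifts all counts by fixed integers and preserves balance. If instead the
tree changes, then the count in a new cell is the sum of the counts in the cells
it succeeds. These cells have distinct ranks, so all but at most one of them are
in $L_t$. A balanced count with mean $z_t(e)$ has expected distance
$\dist(z_t(e),\Z)$ from the integer nearest to its mean. So by~\eqref{eq:imb},
the imbalance in $\cT_t$ is at most $2\sum_{e\in L_t}\ell_e\dist(z_t(e),\Z)$.
Rebalance once more.

By Lemma~\ref{lem:fractional}, the expected total tree cost is
$O(N^2)\,OPT_\cT$. By Theorem~\ref{thm:ch}, the true cost is no larger, and
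$\E[OPT_\cT]$ is at most $O(N\log N)$ times the optimal cost of the instance.
\end{proof}

\section{A Reduction to Few Stands}
\label{sec:reduction}

We now return to an arbitrary $k$-taxi instance. Set $K:=300k$.

\begin{proposition}\label{prop:reduction}
A randomized online procedure turns any $k$-taxi instance into an instance with
$K+1$ stands and the same rides, whose expected optimal cost is at most
$(K^2+6)\,OPT$.
\end{proposition}

We keep stands only at certain \emph{marked} slots, and we unmark a slot for one
of two reasons. Either we decide that its taxi has already been used, or we let
its taxi wait at a newer slot nearby. Both decisions are timed by an artificial
clock, which runs only when there are too many marks. We organize them by
growing moats, as in Goemans and Williamson~\cite{GW95}. Moats in space and time
were used for matching with delays in~\cite{BKLS18}, and exponential timers were
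used for that problem in~\cite{EKW16}.

\subsection{Choosing the Stands}

The clock starts at $0$. Let $\theta(x)$ be its value when the token $x$ is
created; the \emph{age} of $x$ is the clock time elapsed since. The \emph{span}
of a pair of tokens is $|\theta(x)-\theta(x')|$, and we put
\[ \omega(x,x'):=d(x,x')+2\,|\theta(x)-\theta(x')| . \]
We maintain a partition of the tokens into \emph{groups}, and a matching $A$
between slots and pick-ups whose edges lie within groups. Initially $A$ is
empty. A token is \emph{free} if $A$ does not match it, and a group is
\emph{active} if it has a free token. An edge from a slot $a$ to a pick-up $s$
is \emph{admissible} if $a$ existed and was free when $s$ was created. For an
active group $Q$, let
\[ m(Q):=\min\{\,d(A|_Q\sd B)\mid
   B\text{ is a perfect matching of $Q$ by admissible edges}\,\}, \]
which is $\infty$ if there is no such $B$.

A new token forms a group of its own, and a new slot is marked. Each token $x$
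has a \emph{moat} $\mu(x)$, which starts at $0$ and grows at the speed of the
clock while the group of $x$ is active. There are three kinds of events.
\begin{description}[itemsep=1pt]
\item[Merge.] When $\mu(x)+\mu(x')=\omega(x,x')$ for tokens in different groups,
  merge the two groups and call $xx'$ a \emph{merge edge}.
\item[Settle.] Each active group $Q$ settles at random, at rate $1/m(Q)$ per
  unit of clock time (at once if $m(Q)=0$). When it does, replace $A|_Q$ by a
  minimizing $B$ and unmark all slots of $Q$.
\item[Point.] When $x,x'$ are marked slots of one group, $x'$ was created after
  $x$, and $d(x,x')$ is at most $K$ times the age of $x$, unmark $x$ and record
  a \emph{pointer} from $x$ to $x'$.
\end{description}

\begin{algorithm}
\caption{Choosing the Stands}\label{alg:stands}
\begin{algorithmic}[1]
\State Create the $k$ initial slots
\For{$t=1,2,\dots$}
  \State Open $p_t$ and $q_t$ if necessary, and request the ride $(p_t,q_t)$
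  \State Create the two tokens of request $t$, and carry out all events that
    are due
  \While{$K$ slots are marked}
    \State Run the clock to the next event, and carry out all events that are due
  \EndWhile
  \State Close every stand that has no marked slot
\EndFor
\end{algorithmic}
\end{algorithm}

Simultaneous events are handled one at a time, in any fixed order, until none is
due. Between requests, fewer than $K$ slots are marked. So at most $K+1$ stands
are ever open, and exactly $K$ slots are marked whenever the clock runs.

We record some invariants. A matched token stays matched, and marked slots are
free. The two ends of a pointer are matched at the same moment, so from every
free slot the pointers lead to a marked slot. The merge edges form a forest
whose trees are the groups. Finally,
\begin{equation}\label{eq:dual}
\mu(x)+\mu(x')\le\omega(x,x')\quad\text{for $x,x'$ in different groups.}
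\end{equation}
This holds when the later token is created, since a moat is at most the age of
its token, and the merge rule preserves it.

Two slots that stay marked are in one group after time at most $\omega/2$, and
then the earlier one is unmarked by the time its age is $d/K$. So each while
loop ends. By induction on $t$, the final clock value $H$ is bounded by a
constant depending on the instance. The number of events is bounded too, so all
expectations below are finite. Let
\[ Y:=\int_0^H(\text{number of active groups at clock time }\theta)\,d\theta . \]
We bound $Y$ in terms of $OPT$ and $kH$, and then $KH$ in terms of $Y$.

\subsection{Bounding the Moats}

\begin{lemma}\label{lem:moats}
At the end there is a schedule $R$ of admissible edges whose idle slots are
free. Both $\E[Y]$ and $\E[d(R)]$ are at most $3\,OPT+6k\,\E[H]$.
\end{lemma}

\begin{proof}
Fix an optimal schedule $O$, and reveal each of its edges when the pick-up
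arrives. At every moment $O$ has $k$ idle slots. So the spans of its edges add
up to at most $kH$, and $\omega(O)\le OPT+2kH$.

Call a group \emph{sealed} if it contains no idle slot of $O$ and no revealed
edge of $O$ leaves it. Write $Y=Y_s+Y_u$ for the contributions of the sealed and
the unsealed groups. At most $k$ groups contain an idle slot. While an edge
$(a,s)$ of $O$ leaves an active group, the moat of its endpoint in that group
grows. By~\eqref{eq:dual}, this edge accounts for at most $\omega(a,s)$ of
$Y_u$. Hence
\begin{equation}\label{eq:unsealed}
Y_u\le kH+\omega(O)\le OPT+3kH .
\end{equation}

For the analysis, we maintain a schedule $R$ for the requests so far, of
admissible edges and with free idle slots. We also maintain a bijection $\beta$
from the idle slots of $O$ to those of $R$, initially the identity. Consider the
graph that joins two tokens if they lie in the same group or on a revealed edge
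of $O$. Each edge of $R$, and each pair $(o,\beta(o))$, will stay within one
component of this graph. The potential is
\[ \Phi:=d(A\sd R)+\sum_o d(o,\beta(o)), \]
which starts at zero. Merges and pointers do not affect it. There are three
other cases.

\emph{A request arrives}, and $O$ matches its pick-up $s$ to $o$. Add
$(\beta(o),s)$ to $R$; this edge is admissible because $\beta(o)$ is free. Let
$\beta$ map the new slot to itself. Then $\Phi$ increases by
$d(\beta(o),s)-d(o,\beta(o))\le d(o,s)$.

\emph{A sealed group $Q$ settles.} A sealed group is a whole component of the
graph and has no idle slot of $O$. So it has no idle slot of $R$, and no edge of
$R$ leaves it. Thus $R|_Q$ is an admissible perfect matching, and
$m(Q)\le d(A|_Q\sd R|_Q)<\infty$. Replace $R|_Q$ by the new $A|_Q$. Then $\Phi$
decreases by at least $m(Q)$.

\emph{An unsealed group $Q$ settles.} The change of $A$ increases $\Phi$ by at
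most $m(Q)$. Some idle slots $b=\beta(o)$ of $R$ may cease to be free, and we
repair each in turn. Let $P$ be the path of $A\sd R$ that starts at $b$. Since
$R$ matches every pick-up, $P$ ends at a free slot $b'$. Replace $R$ by
$R\sd P$, and set $\beta(o):=b'$. The first term of $\Phi$ decreases by $d(P)$,
and the second increases by at most $d(b,b')\le d(P)$. The edges of $P$ are
admissible and lie in one component, so all invariants are restored.

While the clock runs, every sealed active group has $0<m(Q)<\infty$ and settles
at rate $1/m(Q)$. So the expected sum of $m(Q)$ over sealed settlements equals
$\E[Y_s]$. Likewise, the expected sum over unsealed settlements is at most
$\E[Y_u]$. At the end we therefore have $\E[\Phi]\le OPT-\E[Y_s]+\E[Y_u]$, and
by~\eqref{eq:unsealed},
\[ \E[Y]+\E[\Phi]\le OPT+2\,\E[Y_u]\le3\,OPT+6k\,\E[H] . \]
This bounds $\E[Y]$. Each settlement increases $d(A)$ by at most $m(Q)$, so
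$\E[d(A)]\le\E[Y]$. Since $d(R)\le d(A)+\Phi$, it also bounds $\E[d(R)]$.
\end{proof}

The proof shows that there are always at least $k$ free slots. In particular,
some stand is always open.

\subsection{Bounding the Clock}

A single group may have many marked slots. The next lemma shows that, on average
over clock time, there are only a constant number of them per active group.

\begin{lemma}\label{lem:clock}
For every outcome of the random choices, $KH\le23\,Y$.
\end{lemma}

\begin{proof}
For each two slots that are at some moment both marked and in the same group,
take the path of merge edges between them. Let $F$ be the union of these paths,
viewed as a forest on all the tokens of the instance. Let $\nu(\theta)$ be the
number of edges $xx'$ of $F$ with $\theta(x)<\theta\le\theta(x')$. Its integral
is the total span of $F$, so
\begin{equation}\label{eq:span}
\int\nu(\theta)\,d\theta\le\omega(F)/2 .
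\end{equation}
From now on we ignore the finitely many clock values at which an event occurs or
a token is created.

\medskip\noindent\emph{The length of $F$.}
Let $\deg(Q)$ be the number of edges of $F$ with exactly one end in the group
$Q$; the other end need not exist yet. Each merge edge is exactly covered by the
moats of its ends when it is added. Hence
\begin{equation}\label{eq:degree}
\omega(F)=\int_0^H\sum_{Q\text{ active}}\deg(Q)\,d\theta .
\end{equation}
An inactive group cannot have degree one. Indeed, an edge leaving it lies on a
path between two slots that are marked at a later time. Neither slot is in the
group, whose tokens are all matched, so the path both enters and leaves it.

At time $\theta$, contract each group and discard the inactive groups of degree
zero. Discard the future tokens too, but give each of the $\nu(\theta)$ edges
from a group to a future token a leaf of its own. The result is a forest, so its
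degrees add up to at most twice its number of vertices. As the inactive groups
have degree at least two,
\[ \sum_{Q\text{ active}}\deg(Q)\le2\cdot\#\{\text{active groups}\}+\nu(\theta). \]
Together with~\eqref{eq:span} and~\eqref{eq:degree}, this gives
$\omega(F)\le4Y$.

\medskip\noindent\emph{Busy times.}
For each edge of $F$, place a weight equal to its $d$-length at the clock value
of its later end. Call $\theta$ \emph{busy} if, for some $\tau>0$, the interval
$[\theta-2\tau,\theta]$ carries weight more than $K\tau$. A compact set of busy
times is covered by finitely many open intervals, each carrying weight more than
$K/2$ times its length. In a minimal such cover, no point lies in three
intervals. Hence the busy times have measure at most $4\omega(F)/K$. They
contribute at most $4\omega(F)$ to
\[ KH=\int_0^H(\text{number of marked slots})\,d\theta . \]

\medskip\noindent\emph{Other times.}
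Let $F_u$ be the subforest of $F$ induced by the tokens $x$ with
$\theta(x)\ge u$. Fix a time $\theta$ that is not busy. For a marked slot $x$ of
age $\tau_x$, let $E_x$ be the component of $x$ in the restriction of
$F_{\theta-2\tau_x}$ to the current group of $x$. Then $d(E_x)\le K\tau_x$.

The trees $E_x$ are pairwise disjoint. For suppose that $E_x$ meets $E_{x'}$,
where $x'$ was created after $x$. Then $\tau_{x'}\le\tau_x$, so $x'\in E_x$ and
$d(x,x')\le K\tau_x$. The pointer rule would already have unmarked $x$. We now
count the marked slots in three classes.
\begin{enumerate}[label=(\alph*),itemsep=2pt]
\item \emph{Some edge of $F$ goes from $E_x$ out of its group.} By disjointness,
  there are at most $\sum_{Q\text{ active}}\deg(Q)$ such slots.
  By~\eqref{eq:degree}, they contribute at most $\omega(F)$.

\item \emph{$E_x$ is a whole tree of $F$.} The marked slots of a group are
  connected in $F$, so by disjointness $x$ is the only marked slot of its group.
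  These slots contribute at most $Y$.

\item \emph{Neither holds.} Then $E_x$ is a component of $F_{\theta-2\tau_x}$
  and is not a whole tree of $F$. Say that a token $v$ \emph{owns} a time
  $u\le\theta(v)$ if $v$ is the last-created token of its component in $F_u$,
  and this component is not a whole tree of $F$. Such a component has an edge to
  a token created before time $u$. So $u$ has at most $\nu(u)$ owners. If
  $\pi(v)$ is the measure of the times that $v$ owns, then
  $\sum_v\pi(v)\le\omega(F)/2$ by~\eqref{eq:span}.

  Charge $x$ to the last-created token $v$ of $E_x$. We have
  $\theta(v)\ge\theta-\tau_x$, and $v$ owns all of
  $[\theta-2\tau_x,\theta(v)]$. Hence $0\le\theta-\theta(v)\le\tau_x\le\pi(v)$.
  So $v$ is charged only during an interval of length $\pi(v)$, and by
  disjointness it is charged by one slot at a time. These slots contribute at
  most $\omega(F)/2$.
\end{enumerate}
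Adding up, $KH\le(4+1+\frac12)\,\omega(F)+Y\le23\,Y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Lemmas~\ref{lem:moats} and~\ref{lem:clock} give
$300k\,\E[H]\le69\,OPT+138k\,\E[H]$. Hence $k\,\E[H]\le OPT/2$, and the final
schedule $R$ has $\E[d(R)]\le6\,OPT$.

We turn $R$ into an offline solution that uses only open stands. Suppose that
$R$ has a taxi waiting at a slot $a$. The slot is free throughout the wait,
since its edge in $R$ is admissible or it is idle at the end. So the taxi can
wait at the marked slot to which the pointers from $a$ lead. Whenever that slot
changes, the taxi moves to the new one before the old stand closes. When $R$
sends it to a pick-up $s$, it pays at most $d(a,s)$ plus the distance it moved
while waiting.

Each pointer is followed by at most $k$ taxis, in the round in which it is
created. Its length is at most $K$ times the clock time for which its tail was
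marked, and these times add up to at most $KH$. The solution therefore costs at
most $d(R)+2kK^2H$, which in expectation is at most $(6+K^2)\,OPT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg:stands}, and feed its steps to the algorithm of
Proposition~\ref{prop:stands} with $N=K+1$ and independent randomness.
Algorithm~\ref{alg:stands} never looks at the positions of our taxis. So,
conditioned on its random choices, the second algorithm faces a fixed input. The
expected cost is at most
$O(N^3\log N)\cdot(K^2+6)\,OPT=O(k^5\log k)\cdot OPT$.
\end{proof}

\section{A Quadratic Lower Bound}
\label{sec:lower}

In \emph{small set chasing}, a single server must move into each of a sequence
of sets $Z_1,Z_2,\dots$ of size at most $w$. The randomized competitive ratio of
this problem on general metrics is $\Omega(w^2)$~\cite{BCR23}. Coester and
Koutsoupias~\cite{CK19} reduced it, in the form of layered graph traversal, to
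the deterministic $k$-taxi problem. The following reduction works with an
oblivious adversary.

\begin{proposition}
The randomized competitive ratio of the $k$-taxi problem on general metrics is
$\Omega(k^2)$.
\end{proposition}

\begin{proof}
We may assume that a $k$-taxi algorithm moves only the taxi that serves the
request, and that it uses a taxi already at the pick-up if there is one. This is
the usual lazy simulation, with the minimum matching distance between the real
and the simulated taxis as the potential.

Let $w:=\lfloor(k+1)/2\rfloor$. Put all the taxis and $k+1$ markers at the
server's starting point, and let $Z_0$ consist of this point. To \emph{send} a
marker from $p$ to $q$ means to request the ride $(p,q)$ and relocate the
marker. The taxis of a lazy algorithm always cover all markers but one, the
\emph{hole}. If the algorithm pays for a request, then the hole was at the
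pick-up, and it moves to where the serving taxi came from. Otherwise the
location of the hole does not change. So the algorithm's cost is the distance
moved by the hole.

When $Z_t$ arrives, the markers occupy exactly the points of $Z_{t-1}$. Reserve
one marker at each of these points. First send the others, of which there are at
least $w$, so that they occupy exactly $Z_t$. Then send the reserved markers
into $Z_t$. The hole is now in $Z_t$, so it chases the sets. Conversely, any
chasing path can be followed offline at the same cost: keep the hole on a
reserved marker during the first stage, and move it to the next point of the
path between the stages. Hence a $\rho$-competitive $k$-taxi algorithm gives a
$\rho$-competitive algorithm for chasing sets of size $w$.
\end{proof}

\end{document}
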